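\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Proj}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ost}{\mathcal{O}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\dv}{\operatorname{div}}

\title{Polar classes and the Cayley--Salmon bound:\\
counting subvarieties in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the maximal subvarieties tangent to a distribution by a universal
expression in first Chern classes. This extends the Cayley--Salmon bound for
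lines on a surface, with the optimal exponent, to subvarieties of any fixed
dimension and degree on an arbitrary complex projective variety. It also gives
bounds of B\'ezout type for weakly special loci in Shimura varieties.
\end{abstract}

\section{Introduction}

This paper is concerned with upper bounds for the number of subvarieties of
small degree on a given complex projective variety. The model is the theorem of
Cayley and Salmon \cite{Salmon}. The lines on a non-ruled surface of degree $d$
in $\Proj^3$ are components of its flecnodal curve, so there are at most
$d(11d-24)$ of them. The remarkable point is the exponent $2$. B\'ezout's
theorem on the Grassmannian gives only $O(d^4)$, and in positive characteristic
nothing better is true. In his ICM address, Katz \cite[\S 3]{Katz} asked for
results of this kind for other curves and in higher dimensions.

Several cases are known. Guth and Zahl \cite{GZ} treated curves of bounded
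degree on a surface in $3$-space. Beheshti and Mukhopadhyay \cite{BeM} showed
that a smooth hypersurface of degree $d\ge 6$ in $\Proj^5$ contains at most
$225d^3-1370d^2+1800d$ planes. In higher codimension the natural parameter is
the \emph{partial degree} $\delta(V)$. It is the least positive integer such
that $V$ is an irreducible component of a set defined by forms of that degree,
and it is at most $\deg V$. Walsh \cite[\S 1.2]{Walsh2} asked whether a
non-ruled surface $V$ contains $O(\deg V\cdot\delta(V))$ lines. The work closest
to ours is that of Tidor, Yu and Zakharov \cite{TYZ}. In the setting of linear
rulings, they generalize the Cayley--Salmon theorem with an auxiliary polynomial
whose degree is controlled by $\delta(V)$.

We answer Katz's question in all dimensions and degrees. Let $V\subset\Proj^N$
be any irreducible variety of dimension $n$, and let $\Hc_{k,e}(V)$ be the space
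of its irreducible subvarieties of dimension $k$ and degree $e$. We prove that
\begin{equation}\label{intro1}
\#\{\text{irreducible components of }\Hc_{k,e}(V)\}
\le C(N,e)\,\deg V\cdot\delta(V)^{n-k}
\end{equation}
(Theorem \ref{count}, Corollary \ref{katz}). In particular, a hypersurface of
degree $d$ in $\Proj^N$ with arbitrary singularities contains $O(d^{N-1})$
isolated conics and $O(d^{N-1})$ isolated twisted cubics. B\'ezout's theorem on
the parameter spaces gives the exponents $3N-1$ and $4N$. Our exponent is
optimal for every $k<n$ and every $e$ (Example \ref{sharp}). If $V$ is smooth,
with hyperplane class $H$, the right hand side of \eqref{intro1} may be replaced
by the intrinsic quantity
$$
C(n,e)\,\bigl(K_V+(n+2)H\bigr)^{n-k}H^k .
$$
Thus on Fano and Calabi--Yau manifolds the number of components is at most
linear in the degree.

The same argument applies to transcendental leaves. Binyamini and Daw \cite{BD}
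bounded the degree of the weakly optimal locus of a subvariety $V$ of a Shimura
variety by a polynomial in $\deg V$. We show that the $m$-dimensional part of
the weakly special locus of $V$, and of the loci of bounded weakly special
defect, has degree $O(\deg V\cdot\delta(V)^{\dim V-m})$
(Theorem \ref{shimura}).

The classical approach uses the loci of high contact (cf.\ \cite{Landsberg,BeM}).
Their classes are computable, but their dimension is hard to control on a
special variety. We use only first order conditions, and apply them repeatedly.
At each step the tangency locus is a divisor of polar type \cite{Piene} on a
Nash blow-up, and we compare it with the corresponding divisor on a nearby
smooth variety. The result is one inequality (Theorem \ref{main}): the maximal
tangent subvarieties of codimension $j$ are components of an effective cycle of
class
$$
2^{j(j-1)/2}\,(L+B)^j .
$$
Here $L$ is the determinant of the normal bundle of the nearby smooth variety,
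and $B$ depends only on the distribution. No transversality is required.

We work over $\C$, and write tensor products of line bundles additively.

\section{Polar classes and tangent subvarieties}

\subsection{A universal bound}

Let $U$ be a smooth projective variety with globally generated tangent bundle,
such as a product of projective spaces or a flag manifold. Fix a Zariski locally
closed subset $U^\circ\subset U$, an algebraic subbundle
$F\subset T_U|_{U^\circ}$ of rank $r$, and an integer $1\le k\le r$.

\begin{definition}
An irreducible closed subvariety $S\subset U$ is \emph{$k$-tangent} if its
general point $u$ lies in $U^\circ$ and satisfies
$$\dim (T_uS\cap F_u)\ge k.$$
A \emph{maximal} $k$-tangent subvariety of a closed set $Z$ is one which is
maximal under inclusion among the $k$-tangent subvarieties contained in $Z$.
\end{definition}

The condition is linear in Pl\"ucker coordinates. Put $a=r-k+1$. For $q\ge a$
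define the subbundle
$$
E_q=\textstyle\bigwedge^aF\wedge\bigwedge^{q-a}T_U\ \subset\
\bigwedge^qT_U|_{U^\circ},
$$
and for $q<a$ put $E_q=0$. Let $u\in U^\circ$, and let $T\subset T_uU$ be a
subspace of codimension $q$. Then $\dim(T\cap F_u)\ge k$ means that
$F_u\to T_uU/T$ has rank less than $a$. Hence
\begin{equation}\label{schubert}
\dim(T\cap F_u)\ge k\iff
(E_q)_u\to\textstyle\bigwedge^q(T_uU/T)\ \text{ is zero}.
\end{equation}
Let $\Ec_q\subset\bigwedge^qT_U$ be the coherent subsheaf of sections whose
restriction to $U^\circ$ lies in $E_q$. Its values span $E_q$ at the points of
$U^\circ$, and it equals $\bigwedge^qT_U$ outside the closure of $U^\circ$. We
call a line bundle $B$ \emph{adapted} if $B$ and all the sheaves
$\Ec_q\otimes B$ are globally generated. By Serre's theorem, any high power of
an ample line bundle is adapted.

Convergence of effective cycles will mean convergence of their currents of
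integration. Equivalently, it is convergence in the Chow variety for the
classical topology.

\begin{definition}\label{limit}
Let $Y\subset U$ be a smooth closed subvariety and $L$ a line bundle on $Y$. An
effective cycle $\Xi$ of dimension $y$ on $Y$ is an \emph{$L$-limit} if it is
the limit of smooth closed subvarieties $Y_\nu\subset Y$ of pure dimension $y$
such that
$$\det N_{Y_\nu/U}\simeq L|_{Y_\nu}.$$
The $Y_\nu$ may be disconnected or empty.
\end{definition}

\begin{exam}
The variety $Y$ itself is an $L$-limit for $L=\det N_{Y/U}$. If $Y=U$ and $L$ is
globally generated, then every divisor in $|L|$ is an $L$-limit.
\end{exam}

\begin{thm}\label{main}
Let $B$ be adapted, let $\Xi$ be an $L$-limit of dimension $y$, and let $Z$ be
the union of some of its components. For $0\le j\le y-k$ there is an effective
cycle $\Xi_j$ on $Y$, of class
$$
[\Xi_j]=2^{j(j-1)/2}\,c_1(L+B)^j\cap[\Xi]\ \in H_*(Y,\mathbb{Q}),
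$$
such that every maximal $k$-tangent subvariety of $Z$ of dimension $y-j$ is a
component of $\Xi_j$.
\end{thm}

\subsection{Limits of polar divisors}

We use the following standard facts about effective cycles on a smooth
projective variety \cite{BaM,Chirka}.
\begin{itemize}
\item The cycles of given dimension and bounded degree form a compact metrizable
space, on which the homology class is locally constant.
\item Push-forward by a morphism is continuous.
\item Suppose that $\Xi_\nu\to\Xi$ and that $\sigma_\nu\to\sigma$ are sections
of a line bundle. If $\sigma$ vanishes identically on no component of $\Xi$,
then $\dv(\sigma_\nu)\cdot\Xi_\nu\to\dv(\sigma)\cdot\Xi$.
\end{itemize}

The first lemma allows us to cut a limit by a section which may vanish on some
of its components.

\begin{lem}\label{cut}
In a smooth projective variety, let $Y_\nu$ be smooth subvarieties of pure
dimension $y\ge1$ converging to $\Xi$. Let $\sigma$ be a section of a globally
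generated line bundle $\Lc$. Then there are smooth divisors
$Y'_\mu\subset Y_{\nu(\mu)}$, cut out by sections of $\Lc$, which converge to a
cycle $\Delta$ such that
$$\Delta\ge\dv(\sigma)\cdot W$$
for every component $W$ of $\Xi$ on which $\sigma$ is not identically zero.
\end{lem}

\begin{proof}
By the theorems of Bertini and Baire there are sections $\sigma_\mu\to\sigma$,
each of which cuts a smooth divisor on every $Y_\nu$ and vanishes identically on
no component of $\Xi$. Put
$$
\Delta_\mu=\dv(\sigma_\mu)\cdot\Xi=\lim_{\nu}\ \dv(\sigma_\mu)\cdot Y_\nu .
$$
These cycles have the same degree, so we may assume that $\Delta_\mu\to\Delta$.
A diagonal sequence gives the $Y'_\mu$. For $W$ as in the statement, the
effective cycles $\Delta_\mu-\dv(\sigma_\mu)\cdot W$ converge to
$\Delta-\dv(\sigma)\cdot W$, which is therefore effective.
\end{proof}

Fix $y\ge1$. Let $p:G\to U$ be the Grassmann bundle of $y$-dimensional subspaces
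of $T_U$, and let $Q$ be its universal quotient bundle, of rank $q=\dim U-y$.
The line bundle $\det Q$ is globally generated and $p$-ample. For $W\subset U$
of pure dimension $y$, let $\widetilde W\subset G$ be its Nash blow-up, the
closure of $\{(u,T_uW): u\in W_{\rm reg}\}$. If $W$ is smooth, then
$\widetilde W\simeq W$ and $Q$ restricts to $N_{W/U}$.

The next lemma is a variant of the specialization theorem for conormal varieties
(Kleiman \cite{Kleiman}, Sabbah \cite{Sabbah}).

\begin{lem}\label{nash}
Let $Y_\nu\to\Xi$ be as in Definition \ref{limit}. A subsequence of the
$\widetilde Y_\nu$ converges to a cycle $\widetilde\Xi$ such that $\widetilde W$
is a component of $\widetilde\Xi$ for every component $W$ of $\Xi$.
\end{lem}

\begin{proof}
Let $A$ be ample on $U$. Then $\det Q+p^*A$ is ample on $G$, and it restricts to
$L+A$ on $\widetilde Y_\nu$. So the degrees of the $\widetilde Y_\nu$ are
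bounded, and a subsequence has a limit $\widetilde\Xi$. We have
$p_*\widetilde\Xi=\Xi$.

Consider the $Q$-valued holomorphic $1$-form $\theta:T_G\to p^*T_U\to Q$. It
restricts to zero on each $\widetilde Y_\nu$. Let $\theta_i$ be its components
in a local frame of $Q$, let $\chi\ge0$ be a cut-off function supported in the
domain of the frame, and let $\omega$ be a K\"ahler form. Passing to the limit
gives
$$
\int_{\widetilde\Xi}\chi\,\sqrt{-1}\,\theta_i\wedge\bar\theta_i\wedge
\omega^{y-1}=0 .
$$
The integrand is non-negative. Hence $\theta$ restricts to zero on the smooth
part of each component of $\widetilde\Xi$.

Some component $W'$ of $\widetilde\Xi$ maps onto $W$. At a general point $(u,T)$
of $W'$, the differential of $p$ maps the tangent space of $W'$ onto $T_uW$. The
vanishing of $\theta$ says that $T_uW\subset T$, so $T=T_uW$. Thus
$W'=\widetilde W$.
\end{proof}

Put $\Lc=\det Q+p^*B$, a globally generated line bundle on $G$. Let
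$I\subset H^0(G,\Lc)$ be the image of $H^0(U,\Ec_q\otimes B)$ under the map
induced by $p^*\bigwedge^qT_U\to\det Q$.

\begin{lem}\label{polar}
Let $W\subset U$ be an irreducible subvariety of dimension $y$ which meets
$U^\circ$ and is not $k$-tangent.
\begin{enumerate}
\item[\rm(1)] A general $\sigma\in I$ is not identically zero on $\widetilde W$.
\item[\rm(2)] For any $\sigma\in I$ with this property, every $k$-tangent
subvariety $S\subset W$ lies in the support of
$p_*(\dv(\sigma)\cdot\widetilde W)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $u\in W$ be general. If $W$ is not contained in the closure of
$U^\circ$, the global sections of $\Ec_q\otimes B$ span the whole fibre of
$\bigwedge^qT_U\otimes B$ at $u$. Otherwise $u\in U^\circ$ and
$\dim(T_uW\cap F_u)<k$, and we use \eqref{schubert}. In both cases some element
of $I$ is non-zero at $(u,T_uW)$.

(2) Let $R$ be the support in question, and suppose that $S\not\subset R$. We
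have $S\ne W$. By Whitney's theorem \cite[\S 19]{Whitney}, at a general point
$u\in S$ every limit of tangent spaces of $W_{\rm reg}$ contains $T_uS$. Take a
general $u\in S\setminus R$ and a point $\tilde u=(u,T)\in\widetilde W$. Then
$\dim(T\cap F_u)\ge k$, so $\sigma(\tilde u)=0$ by \eqref{schubert}.

Choose $\tau\in H^0(G,\Lc)$ with $\tau(\tilde u)\ne0$. Let $W_1$ and $W_2$ be
the normalizations of $W$ and $\widetilde W$. The morphism $W_2\to W_1$ is
proper and birational, so we may regard $\tau/\sigma$ as a rational function on
$W_1$. If it has a pole along a prime divisor of $W_1$, then $\sigma$ vanishes
on the strict transform of that divisor, and so the divisor maps into $R$. By
normality, $\tau/\sigma$ is regular on the part of $W_1$ over $W\setminus R$.
It is therefore regular at the points of $W_2$ over $\tilde u$. This contradicts
$\sigma(\tilde u)=0\ne\tau(\tilde u)$.
\end{proof}

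\begin{proof}[Proof of Theorem \ref{main}]
Put $D=L+B$ and $L_j=L+(2^j-1)D$. We construct inductively an $L_j$-limit
$\Xi_j$ of dimension $y-j$, in the required class, with the following property.
\begin{itemize}
\item[$(*_j)$] Every maximal $k$-tangent subvariety of $Z$ of dimension at most
$y-j$ lies in a component of $\Xi_j$ which is contained in $Z$.
\end{itemize}
This implies the theorem. We start with $\Xi_0=\Xi$.

Suppose that $j<y-k$ and that $\Xi_j=\lim Y_\nu$ has been constructed. We may
assume that all the $Y_\nu$ have class $[\Xi_j]$. We work on the Grassmann
bundle of subspaces of dimension $y-j$. Let $\mathcal W$ be the set of
components of $\Xi_j$ which lie in $Z$ and properly contain a maximal
$k$-tangent subvariety of $Z$. Each $W\in\mathcal W$ meets $U^\circ$, and by
maximality it is not $k$-tangent. By Lemma \ref{polar}(1), some $\sigma\in I$ is
non-zero on $\widetilde W$ for all $W\in\mathcal W$.

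By Lemma \ref{nash}, after passing to a subsequence, these $\widetilde W$ are
components of $\lim\widetilde Y_\nu$. Lemma \ref{cut} then gives smooth divisors
$Y'_\mu\subset\widetilde Y_{\nu(\mu)}$ converging to a cycle $\Delta$ with
$\Delta\ge\dv(\sigma)\cdot\widetilde W$ for all $W\in\mathcal W$. Put
$\Xi_{j+1}=p_*\Delta$.

On $\widetilde Y_\nu\simeq Y_\nu$ the line bundle $\Lc$ is $L_j+B=2^jD$. Hence
the $p(Y'_\mu)$ are smooth, and the determinant of their normal bundle in $U$ is
$L_j+2^jD=L_{j+1}$. They converge to $\Xi_{j+1}$. So $\Xi_{j+1}$ is an
$L_{j+1}$-limit, and its class is $2^jc_1(D)\cap[\Xi_j]$, as required.

Finally, let $S$ be a maximal $k$-tangent subvariety of $Z$ with $\dim S<y-j$.
By $(*_j)$ it lies in some $W\in\mathcal W$. By Lemma \ref{polar}(2) it lies in
a component of $p_*(\dv(\sigma)\cdot\widetilde W)$. That component is a
component of $\Xi_{j+1}$ and is contained in $W\subset Z$. This proves
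$(*_{j+1})$.
\end{proof}

\subsection{Degree bounds}

We now take $U=\Proj^N\times\Proj^M$, with first projection $\pi$. To treat
singular varieties we need Walsh's converse to B\'ezout's inequality, which
builds on work of Chardin and Philippon \cite{CP}.

Let $V\subset\Proj^N$ be irreducible of codimension $c$. For $1\le i\le c$, let
$d_i$ be the least integer with the following property: every component
containing $V$ of the zero set of the forms of degree $d_i$ in the ideal of $V$
has codimension at least $i$. Thus $d_1\le\dots\le d_c=\delta(V)$. By
\cite[Theorem 5.5]{Walsh1} (see also \cite[\S 2.2]{Walsh2}),
\begin{equation}\label{walsh}
d_1\cdots d_c\le C(N)\deg V .
\end{equation}

\begin{thm}\label{degree}
Given $U^\circ\subset\Proj^N\times\Proj^M$, $F$ and $k$, there is a constant $C$
with the following property. Let $V\subset\Proj^N$ be irreducible of dimension
$n$. Then $V\times\Proj^M$ has finitely many maximal $k$-tangent subvarieties
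$S$, and for $0\le m\le n$,
$$
\sum_{\dim\pi(S)=m}\deg\pi(S)\ \le\ C\deg V\cdot\delta(V)^{n-m}.
$$
If $V$ is smooth, the sum is also at most $C\,(K_V+(n+2)H)^{n-m}H^m$.
\end{thm}

\begin{proof}
Let $h$ and $h'$ be the hyperplane classes of the two factors, and fix an
adapted $B=b(h+h')$. Put $y=n+M$. Suppose that $V\times\Proj^M$ is a component
of an $L$-limit $\Xi$. If $\dim S=y-j$ and $\dim\pi(S)=m$, then a general fibre
of $S\to\pi(S)$ has dimension $y-j-m$ and degree at least one. Hence
$\deg\pi(S)\le\int_Sh^mh'^{\,y-j-m}$. Since $h$ and $h'$ are nef, Theorem
\ref{main} bounds our sum by
\begin{equation}\label{sum}
\sum_{j=0}^{y-\max(k,m)}2^{j(j-1)/2}\int_\Xi(L+B)^j\,h^m\,h'^{\,y-j-m}.
\end{equation}

For the first assertion put $c=N-n$, and choose general forms $f_1,\dots,f_c$
of degrees $d_1,\dots,d_c$ in the ideal of $V$. By induction on $i$, every
component of $\{f_1=\dots=f_i=0\}$ containing $V$ has codimension $i$. Starting
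from the constant sequence $\Proj^N$, apply Lemma \ref{cut} successively to
$f_1,\dots,f_c$. After $i$ steps we have a limit of smooth complete
intersections of type $(d_1,\dots,d_i)$ with a component $W$ such that
$V\subset W\subset\{f_1=\dots=f_i=0\}$. The induction continues because
$f_{i+1}$ does not vanish identically on $W$. For $i=c$ we have $W=V$.

Thus $V\times\Proj^M$ is a component of an $L$-limit $\Xi$ with
$$
L=(d_1+\dots+d_c)\,h,\qquad [\Xi]=d_1\cdots d_c\,h^c .
$$
Since $h^{n+1}\cap[\Xi]=0$, only the powers $L^i$ with $i\le n-m$ contribute to
\eqref{sum}. So \eqref{sum} is at most a constant times
$d_1\cdots d_c\,\delta(V)^{n-m}$, and we conclude by \eqref{walsh}.

If $V$ is smooth, take $Y=\Xi=V\times\Proj^M$ and $L=K_V+(N+1)H$. Put
$\lambda=K_V+(n+2)H$. Then \eqref{sum} is a linear combination, with bounded
coefficients, of the numbers $\lambda^iH^{n-i}$ for $i\le n-m$. The class
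$\lambda-H$ is nef, being the determinant of the globally generated bundle
$N_{V/\Proj^N}(-1)$. Hence $0\le\lambda^iH^{n-i}\le\lambda^{n-m}H^m$ for these
$i$.
\end{proof}

\section{Counting subvarieties}

\subsection{Subvarieties of given degree}

Let $k,e\ge1$. The integral subschemes of $\Proj^N$ of dimension $k$ and degree
$e$ form an open subset $\Hc_{k,e}$ of finite type of the Hilbert scheme. We
give it the reduced structure, and write $\Lambda_t$ for the subvariety
corresponding to a point $t$. For $V\subset\Proj^N$, let $\Hc_{k,e}(V)$ be the
closed subset of those $t$ with $\Lambda_t\subset V$.

For an irreducible component $T$ of $\Hc_{k,e}(V)$, let $V_T$ be the closure of
$\bigcup_{t\in T}\Lambda_t$. Put
$$
s_m(V)=\sum_{T:\ \dim V_T=m}\deg V_T\qquad(k\le m\le\dim V).
$$
Components which sweep out the same variety are counted separately. In
particular $s_k(V)/e$ is the number of isolated points of $\Hc_{k,e}(V)$,
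including those for which $\Lambda_t$ lies in a locus swept out by other
members.

\begin{thm}\label{count}
Let $V\subset\Proj^N$ be an irreducible variety of dimension $n$.
\begin{enumerate}
\item[\rm(1)] We have $s_m(V)\le C(N,e)\,\deg V\cdot\delta(V)^{n-m}$.
\item[\rm(2)] If $V$ is smooth, then
$s_m(V)\le C(n,e)\,(K_V+(n+2)H)^{n-m}H^m$.
\end{enumerate}
\end{thm}

\begin{proof}
Embed $\Hc_{k,e}$ in some $\Proj^M$ as a locally closed subset, and put
$$
U^\circ=\{(x,t): x\in(\Lambda_t)_{\rm reg}\},\qquad
F_{(x,t)}=T_x\Lambda_t\oplus0 .
$$
This is the locus where the universal family is smooth over its base, and $F$ is
the relative tangent bundle. It has rank $k$.

For an irreducible closed subset $T\subset\Hc_{k,e}$, let
$S_T\subset\Proj^N\times\Proj^M$ be the closure of the universal family over
$T$. It is irreducible of dimension $\dim T+k$, and it is $k$-tangent.
Conversely, let $S$ be $k$-tangent, and let $T$ be the closure of the image of
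$S\cap U^\circ$ in $\Hc_{k,e}$. The differential of $S\cap U^\circ\to T$ has a
kernel of dimension at least $k$ at a general point. By generic smoothness,
$\dim S\ge\dim T+k$. Since $S\subset S_T$, we get $S=S_T$.

Now $S_T\subset V\times\Proj^M$ if and only if $T\subset\Hc_{k,e}(V)$. Hence the
maximal $k$-tangent subvarieties of $V\times\Proj^M$ are the $S_T$ for the
irreducible components $T$ of $\Hc_{k,e}(V)$, and $\pi(S_T)=V_T$. Theorem
\ref{degree} gives both bounds, with constants depending on $N$ and $e$.

In (2) we may first re-embed $V$ in $\Proj^{2n+1}$, by a general projection or a
linear inclusion. This changes neither $H$ nor $s_m(V)$, and it removes the
dependence on $N$.
\end{proof}

\begin{cor}\label{katz}
The number of irreducible components of $\Hc_{k,e}(V)$ is at most
$$
C(N,e)\,\deg V\cdot\delta(V)^{n-k}\ \le\ C(N,e)\,(\deg V)^{n-k+1}.
$$
If $V$ contains more irreducible subvarieties of dimension $k$ and degree $e$
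than the first of these numbers, then it contains a variety of dimension $k+1$
swept out by such subvarieties. If $V$ is smooth and $-K_V$ is nef, the number
of components is at most $C(n,e)\deg V$.
\end{cor}

\begin{proof}
The number of components is at most $\sum_{m\ge k}s_m(V)$. If $\Hc_{k,e}(V)$ has
more points than components, then it contains a curve, and the members of that
curve sweep out a variety of dimension $k+1$. If $-K_V$ is nef, then
$(K_V+(n+2)H)^{n-m}H^m\le(n+2)^{n-m}H^n$.
\end{proof}

\begin{exam}[The exponent is optimal]\label{sharp}
Let $k<n$ and $c=n+1-k$. In affine coordinates $x_1,\dots,x_{n+1}$ put
$$
y_1=x_{k+1}-x_1^e,\qquad y_i=x_{k+i}\quad(2\le i\le c).
$$
Let $P(y)=(y-1)\cdots(y-s)$, and let $X\subset\Proj^{n+1}$ be the hypersurface
$$
\sum_{i=1}^c x_1^{(i-1)(e^2+1)}P(y_i)=0 .
$$
Its degree is at most $es+c(e^2+1)$. For $a\in\{1,\dots,s\}^c$ it contains the
closure $\Lambda_a$ of $\{y=a\}$, which is an integral complete intersection of
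type $(e,1,\dots,1)$ and dimension $k$.

A first order deformation of $\Lambda_a$ in $\Proj^{n+1}$ has the form
$y_i=a_i+\varepsilon\varphi_i$, where $\varphi_i$ is the restriction of a
polynomial of degree at most $e$. In the coordinates $x_1,\dots,x_k$ on
$\{y=a\}$, it has degree at most $e^2$. If the deformation stays in $X$, then
$$
\sum_{i=1}^cP'(a_i)\,x_1^{(i-1)(e^2+1)}\varphi_i=0 .
$$
Comparing powers of $x_1$ shows that all the $\varphi_i$ vanish. So $X$ contains
$s^{n-k+1}$ isolated members, and $\deg X=O(s)$. Summing over the components of
$X$, we see that the exponent $n-k+1$ in Corollary \ref{katz} cannot be lowered.
\end{exam}

\begin{rem}[Positive characteristic]
In characteristic $p$, if $q$ is a power of $p$, the Fermat surface of degree
$q+1$ contains $(q+1)(q^3+1)$ lines. So Theorem \ref{count} fails there.
\end{rem}

\subsection{Explicit constants for linear subspaces}

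For linear subspaces we can work on the flag manifold, where $B$ is explicit.
Let $g=(k+1)(n+1-k)$ be the dimension of the Grassmannian of $k$-planes in
$\Proj^{n+1}$. Let $\sigma_i$ be the class of the $k$-planes meeting a fixed
linear space of codimension $k+i$.

\begin{cor}\label{explicit}
A reduced hypersurface of degree $d$ in $\Proj^{n+1}$ contains at most
$$
2^{(g-1)(g-2)/2}\sum_{i=1}^{n+1-k}\binom{g-1}{i-1}\,d^{\,i}
\int\sigma_i\,\sigma_1^{g-i}
$$
isolated $k$-planes.
\end{cor}

\begin{proof}
Let $U=U^\circ$ be the manifold of pairs $(x,\Lambda)$, where $\Lambda$ is a
$k$-plane and $x\in\Lambda$. Let $F$ be the relative tangent bundle over the
Grassmannian, $h$ the hyperplane class, and $\mathcal S$ the tautological bundle
of rank $k+1$. Then $F$ is a quotient of $\mathcal S(h)$, and
$\mathcal S(\sigma_1)\simeq\bigwedge^k\mathcal S^*$ is globally generated. Hence
$F(\sigma_1)$ is globally generated. Since $E_q=F\wedge\bigwedge^{q-1}T_U$ for
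$q\ge1$, the bundle $B=\sigma_1$ is adapted.

The preimage $Z$ of the hypersurface is an $L$-limit of class $dh$, with $L=dh$.
As in the proof of Theorem \ref{count}, each isolated $k$-plane gives a maximal
$k$-tangent subvariety $S$ of $Z$. It has codimension $g-1$ in $Z$, and
$\int_Sh^k=1$. By Theorem \ref{main} their number is at most
$$
2^{(g-1)(g-2)/2}\int_U dh\,(dh+\sigma_1)^{g-1}h^k .
$$
The push-forward of $h^{k+i}$ to the Grassmannian is $\sigma_i$, which gives the
formula.
\end{proof}

\begin{table}[htb]
\centering
\begin{tabular}{|c|l|}\hline
Subspaces & Upper bound\\ \hline\hline
lines in $\Proj^3$ & $2^3\,d(3d+2)$\\ \hline
lines in $\Proj^4$ & $2^{10}\cdot5\,d(d+1)(2d+1)$\\ \hline
planes in $\Proj^5$ & $2^{28}\cdot14\,d(10d^2+12d+3)$\\ \hline
\end{tabular}
\caption{Isolated linear subspaces on a hypersurface of degree $d$ with
arbitrary singularities.}\label{tab}
\end{table}

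\begin{rem}[Known cases]
The first line of Table \ref{tab} is weaker than the classical bound by a
constant factor. So is the last line, compared with \cite{BeM}, when the
hypersurface is smooth. For linear subspaces, Theorem \ref{count}(1) also
overlaps with \cite{TYZ}, which uses approximate complete intersections and
their Jacobian matrices instead of specialization. What Theorem \ref{count} adds
is the treatment of subvarieties of arbitrary degree and dimension, of all
components of the Hilbert scheme, and the intrinsic bound (2). We have not tried
to optimize the constants or to make their dependence on $e$ explicit.
\end{rem}

\subsection{Weakly special loci}

Let $\Sh=\Gamma\backslash\Dc$ be a connected Shimura variety, with adjoint group
$\mathbf G$ and $\Gamma$ neat. Let $\rho:\Dc\to\Sh$ be the uniformization and
$\check\Dc\supset\Dc$ the compact dual. Fix a locally closed embedding
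$\Sh\subset\Proj^N$. The degree and partial degree of a subvariety of $\Sh$ are
those of its closure.

The \emph{weakly special defect} of an irreducible subvariety $A\subset\Sh$ is
its codimension in the smallest weakly special subvariety containing it. Let
$V\subset\Sh$ be closed and irreducible of dimension $n$. For $k\ge1$ and
$c\ge0$, let $V(k,c)$ be the Zariski closure of the union of all irreducible
$A\subset V$ of dimension at least $k$ and defect at most $c$. For example,
$V(1,0)$ is the closure of the union of the positive-dimensional weakly special
subvarieties of $V$.

\begin{thm}\label{shimura}
The components of $V(k,c)$ of dimension $m$ have total degree at most
$$
C\deg V\cdot\delta(V)^{n-m}\ \le\ C(\deg V)^{n-m+1},
$$
where $C$ depends only on $\Sh$ and its embedding.
\end{thm}

We translate the problem into one about leaves, following Binyamini and Daw
\cite{BD}. We use three known facts, all recalled in \cite[\S\S 4--5]{BD}.
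\begin{itemize}
\item[(a)] The standard principal bundle
$\mathcal P=\Gamma\backslash(\Dc\times\mathbf G(\C))$ over $\Sh$ is algebraic.
So are its flat connection, whose leaves are the images of $\Dc\times\{g\}$, and
the map $\beta:\mathcal P\to\check\Dc$, $[x,g]\mapsto g^{-1}x$
\cite[Chapter III]{Milne}.
\item[(b)] The weakly special subvarieties are the images of the pre-weakly
special subdomains $\Dc'\subset\Dc$. Each $\Dc'$ is open in a smooth irreducible
subvariety $\check\Dc'\subset\check\Dc$. In a fixed projective embedding of
$\check\Dc$, the degrees of the $\check\Dc'$ are bounded by some integer $e$.
\item[(c)] (Weak Ax--Schanuel; \cite{MPT} and \cite[Lemma 5.16]{DR}.) A
\emph{subvariety} of $\Dc$ is an analytic component of the intersection of $\Dc$
with an algebraic subvariety of $\check\Dc$. An \emph{intersection component} is
an analytic component of the intersection of $\rho^{-1}(V)$ with a subvariety of
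$\Dc$. Its \emph{Zariski defect} is its codimension in the smallest subvariety
of $\Dc$ containing it. If every strictly larger intersection component has
strictly larger Zariski defect, then that smallest subvariety is pre-weakly
special.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{shimura}]
Let $\Hc_r$ be the reduced Hilbert scheme of integral subvarieties
$\Lambda_t\subset\check\Dc$ of dimension $r$ and degree at most $e$. Put
$$
U_r^\circ=\{(z,t)\in\mathcal P\times\Hc_r:\ \beta(z)\in(\Lambda_t)_{\rm reg}\}.
$$
Let $F_{(z,t)}$ consist of the vectors $(v,0)$ with $v$ horizontal and
$d\beta(v)$ tangent to $\Lambda_t$. Since $d\beta$ is an isomorphism on
horizontal spaces, $F$ is an algebraic vector bundle of rank $r$. The variety
$\mathcal P\times\Hc_r$ is quasi-projective. We embed it in
$\Proj^N\times\Proj^M$ so that $\pi$ induces the projection to $\Sh$.

Let $(r,l)$ range over the pairs with $k\le l\le r\le\dim\Sh$ and $r-l\le c$.
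For each pair, let $S$ range over the maximal $l$-tangent subvarieties of
$\overline V\times\Proj^M$, with respect to $U_r^\circ$ and $F$. By Theorem
\ref{degree}, it is enough to prove that
\begin{equation}\label{union}
V(k,c)=\bigcup_{(r,l)}\ \bigcup_S\ \pi(S)\cap\Sh .
\end{equation}

Let $A\subset V$ be irreducible of dimension $l\ge k$ and defect at most $c$.
Then $A\subset\rho(\Dc')$, where $\Dc'$ is pre-weakly special of some dimension
$r\le l+c$. Choose a small connected complex submanifold
$A_0\subset\Dc'\cap\rho^{-1}(A)$ of dimension $l$, and let $t\in\Hc_r$
correspond to $\check\Dc'$. The manifold
$$\{([x,1],t):x\in A_0\}\subset U_r^\circ$$
has dimension $l$ and is tangent to $F$. Its Zariski closure $S_0$ is
irreducible. On $(S_0)_{\rm reg}\cap U_r^\circ$, the closed condition
$\dim(T_uS_0\cap F_u)\ge l$ holds on a Zariski dense set, so $S_0$ is
$l$-tangent. Also $\pi(S_0)=\overline A\subset\overline V$. Thus $S_0$ lies in
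one of the $S$, and $A\subset\pi(S)$. The right side of \eqref{union} is closed,
so it contains $V(k,c)$.

Conversely, let $u=([x,g],t)$ be a general point of one of the $S$. Near $u$, the
pair $(g,t)$ is a holomorphic map on $S$ whose differential kills $TS\cap F$. By
the constant rank theorem, its fibre through $u$ has dimension at least $l$. So
$\rho^{-1}(V)\cap g\Lambda_t$ has dimension at least $l$ at $x$. Hence $x$ lies
on an intersection component of dimension at least $l$ and Zariski defect at
most $r-l$.

Among the intersection components through $x$ of Zariski defect at most $r-l$,
choose $A_1$ of maximal dimension. By (c), it lies in a pre-weakly special
$\Dc'$ with $\dim\Dc'-\dim A_1\le r-l\le c$. Let $A$ be an irreducible component
of $V\cap\rho(\Dc')$ containing $\rho(A_1)$. Then $A$ has dimension at least
$l\ge k$ and defect at most $c$, and it contains $\pi(u)=\rho(x)$. Since $u$ is
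general and $V(k,c)$ is closed, $\pi(S)\cap\Sh\subset V(k,c)$. This proves
\eqref{union}.
\end{proof}

\begin{rem}
Suppose that $V$ has only finitely many maximal weakly special subvarieties of
positive dimension. They are then the components of $V(1,0)$, so those of
dimension $m$ have total degree $O(\deg V\cdot\delta(V)^{n-m})$. Unlike
\cite{BD}, our argument bounds the degree of the locus without producing
equations for it.
\end{rem}

\end{document}
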